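\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sB}{\mathsf{B}}

\begin{document}
\title{Metaplectic reciprocity and Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hecke algebra action that computes Whittaker functions on an $n$-fold metaplectic cover extends to the double affine Hecke algebra at every integer level $m$. We prove a reciprocity law for these representations, for arbitrary reduced root systems: Cherednik's Fourier automorphism exchanges the level and the degree of the cover. It follows that the metaplectic representation is an $SL_2(\Z)$-twist of the polynomial representation exactly when $m$ and $n$ are coprime. This is an Iwahori--metaplectic duality at the $q$-level, under which ordinary Macdonald polynomials degenerate to metaplectic Whittaker functions. Conversely, we show that Macdonald polynomials are eigenfunctions of an ordered product over the rational numbers, whose factor at $a/n$ is built from the Whittaker functions of the $n$-fold cover. As an application, we construct stable bases of the polynomial representation in every type, and prove a wall-crossing formula of the kind conjectured by Gorsky and Negu\c{t} in type $A$.
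\end{abstract}
\maketitle

\section{Introduction}

Brubaker, Buciumas, Bump and Gustafsson \cite{BBBG} discovered that certain components of the spherical Whittaker function on an $n$-fold cover of $GL_r$ are Iwahori--Whittaker functions of $GL_r$ itself. Venkateswaran \cite{V} proved their conjecture about the remaining components, and traced this \emph{Iwahori--metaplectic duality} to identities in the affine Hecke algebra. Both sides of the duality are limits as $q\to\infty$. On one side are the Macdonald polynomials, and on the other the quasi-polynomial eigenfunctions of Sahi, Stokman and Venkateswaran \cite{SSV1,SSV2}. One would like a duality that holds before the limit is taken. An example at the end of \cite{V} shows that the obvious candidate fails.

In this paper, we show that an exact duality exists for all reduced root systems, and that it comes from a reciprocity law. The metaplectic representation of the affine Hecke algebra has a natural extension to the double affine Hecke algebra $\HH$ for every integer $m$, which we call the level. The extension studied in \cite{SSV2} has level zero. The duality holds when the level is prime to $n$.

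More precisely, let $E$ be a Euclidean space and $\Phi\subset E^*$ a reduced irreducible root system spanning $E^*$, with long roots of squared length $2$. Write $W$ for its Weyl group, $\alpha_1,\dots,\alpha_r$ for the simple roots and $\varphi$ for the highest root. Fix a lattice $\Lambda$ between the coroot lattice $Q^\vee$ and the coweight lattice $P^\vee$. Let $t_\alpha$ be indeterminates depending only on the length of $\alpha$, and set $t_i=t_{\alpha_i}$, $t_0=t_\varphi$ and $\K=\mathbb{Q}(t_\alpha)$. The field $\F$ is obtained from $\K$ by adjoining all real powers of an indeterminate $q$. The algebra $\HH$ is generated over $\F$ by $T_0,\dots,T_r$ and $X^\mu$ for $\mu\in Q^\vee$ (see Definition \ref{def:DAHA}).

For $m\in\Z$ and $n\in\Z_{\geq1}$, put
\[
a_0(y)=m-\varphi(y),\quad z_0=qx^{-n\varphi^\vee},\qquad a_i(y)=\alpha_i(y),\quad z_i=x^{n\alpha_i^\vee}\quad(1\le i\le r).
\]
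The representation $\pi_{m,n}$ of \emph{level} $m$ and \emph{degree} $n$ acts on $\F[E]=\bigoplus_{y\in E}\F x^y$ by $\pi_{m,n}(X^\mu)x^y=x^{y+n\mu}$ and
\begin{equation}\label{eq:rep}
\pi_{m,n}(T_j)x^y=t_j^{\chi(d)}z_j^{-d}x^y+(t_j-t_j^{-1})\frac{1-z_j^{-\lfloor d\rfloor}}{1-z_j}\,x^y,\qquad d=\frac{a_j(y)}{n},
\end{equation}
where $\chi$ is the indicator function of $\Z$. The restriction of $\pi_{0,1}$ to $\F[\Lambda]$ is Cherednik's polynomial representation $\pi$, whose $Y$-eigenfunctions are the nonsymmetric Macdonald polynomials $E_\lambda$.

The action of $T_1,\dots,T_r$ and $X^\mu$ depends on neither $m$ nor $q$, and we denote it by $\pi_n$. After rescaling monomials by Gauss sums, $\pi_n$ acting on $\F[\Lambda]$ becomes the metaplectic representation of \cite{CGP,SSV1} for an $n$-fold cover whose metaplectic coroots are the $n\alpha^\vee$; see \cite[Section 9]{SSV2}. For $m>0$, the operators \eqref{eq:rep} are those attached by Patnaik and Pusk\'as \cite{PP2} to the $n$-fold cover of the loop group, with the normalized Gauss sums set to $1$ and the $\rho$-shift removed. These identifications explain our terminology, but the proofs do not use them.

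Let $y_+$ and $y_-$ be the dominant and antidominant elements of $Wy$, and let $u_y,v_y\in W$ be shortest with $u_yy_+=y$ and $v_yy=y_-$. The \emph{Iwahori--Whittaker functions of degree $n$} (see \cite{PP1}) come in two versions, which differ by inverting $x$ and the $t_\alpha$:
\[
J^n_y=\pi_n(T_{v_y})^{-1}x^{y_-},\qquad K^n_y=\pi_n(T_{u_y})x^{y_+}.
\]
For $m>0$, write $y=wc$, where $c$ lies in the closed fundamental alcove of level $m$ and $w$ is a shortest element of the affine Weyl group acting at level $m$. The \emph{Iwahori--Whittaker functions of the loop group} are
\[
I^{m,n}_y=q^{-|c|^2/2mn}\,\pi_{m,n}(T_w)x^c .
\]
Let $\sigma$ be Cherednik's Fourier automorphism of $\HH$. Our first main result is the following reciprocity law.

\begin{theorem}\label{thm:recip}
Let $m,n\geq1$. The $I^{m,n}_y$ form a basis of $\F[E]$, and the invertible operator $\cS_{m,n}$ defined by $\cS_{m,n}I^{m,n}_y=J^m_y$ satisfies
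\[
\cS_{m,n}\,\pi_{m,n}(h)=\pi_{-n,m}(\sigma h)\,\cS_{m,n}\qquad(h\in\HH).
\]
\end{theorem}

Thus the loop group at level $m$ and degree $n$ is matched with the finite-dimensional group in degree $m$. The theorem relates different covers even when $m=1$ or $n=1$.

Iterating this law in the manner of the Euclidean algorithm leads to our other results. Define operators on $\F[E]$ by
\[
\sJ_nx^y=J^n_y,\qquad \sK_nx^y=K^n_y,\qquad R_n=\sK_n^{-1}\sJ_n,\qquad G^\theta x^y=q^{\theta|y|^2/2}x^y .
\]
The matrix $R_n$ compares the two Whittaker bases of the $n$-fold cover, and does not involve $q$. For a rational number $\zeta$ with denominator $n$, and for real $\theta>0$, set
\begin{equation}\label{eq:B}
R(\zeta)=G^{\zeta}R_nG^{-\zeta},\qquad \sB_\theta=\sJ_1\prod_{\zeta\in\mathbb{Q},\ 0<\zeta\le\theta}R(\zeta).
\end{equation}
Here $\zeta$ increases from left to right, and only finitely many factors act nontrivially on any given vector. Let $\Gamma$ be the group of automorphisms of $\HH$ given by Cherednik's projective action of $SL_2(\Z)$. A \emph{twist} of a representation is any representation isomorphic to its pullback by an element of $\Gamma$. Let $\mathbf{1}^-$ be the antisymmetrizer of the finite Hecke algebra, so that $\cW^n_\lambda=\pi_n(\mathbf{1}^-)x^\lambda$ gives the metaplectic spherical Whittaker function. The duality at the $q$-level reads as follows.

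\begin{theorem}\label{thm:duality}
Let $m\in\Z$ and $n\geq1$.
\begin{enumerate}
\item The representation $\pi_{m,n}$ is a twist of $\pi_{0,\gcd(m,n)}$. Its restriction to $\F[\Lambda]$ is a twist of the polynomial representation if and only if $\gcd(m,n)=1$.
\item Suppose $\gcd(m,n)=1$, and let $\theta=a/n\in(0,1]$ with $am\equiv1\bmod n$. Put $\Xi_\theta=\sB_\theta G^\theta\sJ_n^{-1}$. There is $\gamma\in\Gamma$ such that
\[
\Xi_\theta\,\pi_{m,n}(h)=\pi_{0,1}(\gamma h)\,\Xi_\theta\qquad(h\in\HH).
\]
Hence the polynomials $\mathcal{E}_\lambda=q^{\theta|\lambda|^2/2}\,\Xi_\theta^{-1}E_\lambda$, for $\lambda\in\Lambda$, form a basis of joint eigenfunctions of the commuting operators $\pi_{m,n}(\gamma^{-1}Y^\mu)$.
\item As $q\to\infty$, the polynomial $\mathcal{E}_\lambda$ tends to a nonzero multiple of $J^n_\lambda$. For antidominant $\lambda$, the image $\pi_n(\mathbf{1}^-)\mathcal{E}_\lambda$ of the antisymmetric Macdonald polynomial tends to the same multiple of $\cW^n_\lambda$.
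\end{enumerate}
\end{theorem}

So the Whittaker functions of all these covers are limits of one family, the ordinary Macdonald polynomials, written in different bases. Part (1) also shows that there is no isomorphism of this kind at level zero when $n>1$.

Conversely, Macdonald polynomials can be recovered from the Whittaker functions of all the covers together. Define $\nabla$ on $\F[\Lambda]$ by
\[
\nabla E_\lambda=q^{|\lambda|^2/2}\prod_{\alpha\in\Phi^+}t_\alpha^{|\alpha(\lambda)|}\cdot E_\lambda .
\]

\begin{theorem}\label{thm:wall}
\begin{enumerate}
\item On $\F[\Lambda]$ we have
\[
\sJ_1^{-1}\,\nabla\,\sJ_1=\Big(\prod_{0<\zeta\le1}R(\zeta)\Big)\,G .
\]
\item Let $\theta>0$ be irrational and $\lambda\in\Lambda$. Up to a factor in $\K^\times$, the polynomial $\sB_\theta x^\lambda$ is the only $b\in\F[\Lambda]$ such that
\begin{enumerate}
\item[(i)] the coefficients of $b$ lie in $\K[q^{\pm1}]$;
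\item[(ii)] $b\in\K^\times x^\lambda+\operatorname{span}\{x^\mu:|\mu|<|\lambda|\}$;
\item[(iii)] if $b=\sum_\mu c_\mu E_\mu$, then each $q^{\theta(|\lambda|^2-|\mu|^2)/2}c_\mu$ has finite limits at $q=0$ and $q=\infty$.
\end{enumerate}
\end{enumerate}
\end{theorem}

We call $\{\sB_\theta x^\lambda\}$ the \emph{stable basis of slope $\theta$}. By \eqref{eq:B}, it changes by $R(a/n)$ when $\theta$ crosses $a/n$. On antisymmetric polynomials and for equal parameters, $R_n$ is essentially the bar involution on the Fock space of Lanini, Ram and Sobaje \cite{LRS}, which governs quantum groups at an $n$th root of unity. In this way these involutions determine the expansion of Macdonald polynomials in Weyl characters (Corollary \ref{cor:weyl}).

The closest earlier results are in type $A$. Condition (iii) is modelled on the Maulik--Okounkov degree bounds for Hilbert schemes of points. For that basis, Negu\c{t} \cite{N} proved a ribbon Pieri rule at slope $a/n$. Gorsky and Negu\c{t} \cite{GN} conjectured that its wall-crossing matrices are the Leclerc--Thibon involutions \cite{LT}, and Kononov and Smirnov \cite{KS} derived this from $3D$-mirror symmetry. Theorems \ref{thm:duality}(2) and \ref{thm:wall}(2) are nonsymmetric counterparts of these results in all types. Our stable bases are defined algebraically, and we make no claim about a geometric model. For finite flag varieties, related wall-crossing and Chevalley formulas appear in \cite{SZZ,KW,MNS}. Induction on slopes along the Stern--Brocot tree was used by Mellit \cite{Me}, and Proposition \ref{prop:five} is similar in spirit to the five-term relation of \cite{GM}. Eigenfunctions of twisted Macdonald and Cherednik operators in fractional powers of $x$ were studied, in a different realization, in \cite{CE,MMP}. When all $t_\alpha=1$, Theorem \ref{thm:recip} reduces to the familiar Fourier transform of modules over a quantum torus.

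The proof of Theorem \ref{thm:recip} rests on one observation. Both affine Hecke subalgebras of $\HH$ have a standard basis in $\F[E]$, and the two bases agree up to scalars on the alcove of level $m+n$. This condition is symmetric in $m$ and $n$, and it determines the representation. Sections \ref{sec:daha} and \ref{sec:reps} set this up, and Section \ref{sec:recip} proves the reciprocity law. In Section \ref{sec:fact} we factor $\cS_{1,1}$ along Farey sequences and prove Theorem \ref{thm:wall}(1). Theorems \ref{thm:duality} and \ref{thm:wall}(2) are proved in Sections \ref{sec:duality} and \ref{sec:stable}.

\section{Double affine Hecke algebras}\label{sec:daha}

\subsection{Root systems and Weyl groups}
With our normalization, $|\varphi^\vee|^2=2$, $\langle\varphi^\vee,y\rangle=\varphi(y)$, and $|\alpha(y)|\le\sqrt2\,|y|$ for all roots $\alpha$. The lattice $Q^\vee$ is even and $\langle P^\vee,Q^\vee\rangle\subseteq\Z$. Let $l$ be the length function and $w_0\in W$ the longest element. Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$, and put $0^*=0$. For $a\in\mathbb{R}$ and $y\in E$, set
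\[
\nu_a(y)=\prod_{\alpha\in\Phi^+,\ \alpha(y)=a}t_\alpha .
\]

The affine Weyl group $\widetilde W$ consists of the elements $\tau(\mu)u$ with $\mu\in Q^\vee$ and $u\in W$. Its simple reflections are $s_0=\tau(\varphi^\vee)s_\varphi$ and $s_1,\dots,s_r$. For $k>0$, it acts on $E$ \emph{at level $k$} by $\tau(\mu)u\cdot y=k\mu+uy$. A fundamental domain for this action is $kC$, where
\[
C=\{y\in E:0\le\alpha(y)\le1\text{ for all }\alpha\in\Phi^+\}.
\]
The affine roots of level $k$ are the functions $b=\alpha+pk$ with $\alpha\in\Phi$ and $p\in\Z$, and we put $t_b=t_\alpha$. Such a root is positive if it is nonnegative on $kC$. The simple affine roots are $a_0=k-\varphi$ and $a_i=\alpha_i$.

\subsection{The algebra and its automorphisms}

\begin{definition}\label{def:DAHA}
The algebra $\HH$ is generated by $T_0,\dots,T_r$ and a copy $\{X^\mu\}$ of the group $Q^\vee$. The relations are the braid relations of $\widetilde W$, the quadratic relations $(T_j-t_j)(T_j+t_j^{-1})=0$, and
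\begin{equation}\label{eq:cross}
T_jX^\mu-s_j(X^\mu)T_j=(t_j-t_j^{-1})\frac{X^\mu-s_j(X^\mu)}{1-X^{\alpha_j^\vee}}.
\end{equation}
Here $s_i(X^\mu)=X^{s_i\mu}$ for $i\geq1$, $s_0(X^\mu)=q^{\varphi(\mu)}X^{s_\varphi\mu}$, and $X^{\alpha_0^\vee}=qX^{-\varphi^\vee}$.
\end{definition}

Let $H_0$ be the subalgebra generated by $T_1,\dots,T_r$, and $H^X$ the subalgebra generated by $H_0$ and the $X^\mu$. The elements $T_w$ and $t(w)$ are defined as usual by reduced words, and $\mathbf{1}^-=\sum_{w\in W}(-1)^{l(w)}t(w)^{-1}T_w$. The homomorphism $\mu\mapsto Y^\mu$ is determined by $Y^\mu=T_{\tau(\mu)}$ for dominant $\mu\in Q^\vee$. In particular $Y^{\varphi^\vee}=T_0T_{s_\varphi}$.

A prime on any object means that $q$ and all $t_\alpha$ have been inverted. We use the following result of Cherednik.

\begin{theorem}[{\cite[Section 3.2]{Ch}, \cite{I1}}]
There are isomorphisms of $\F$-algebras $\varepsilon,\eta:\HH\to\HH'$ and an automorphism $\tau_+$ of $\HH$ such that, for $1\le i\le r$ and $0\le j\le r$,
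\begin{align*}
\varepsilon&:\quad T_i\mapsto T_i^{-1},\quad X^\mu\mapsto Y^\mu,\quad Y^\mu\mapsto X^\mu;\\
\eta&:\quad T_j\mapsto T_j^{-1},\quad X^\mu\mapsto X^{-\mu};\\
\tau_+&:\quad T_i\mapsto T_i,\quad X^\mu\mapsto X^\mu,\quad T_0\mapsto q^{-1}X^{\varphi^\vee}T_0^{-1}.
\end{align*}
\end{theorem}

The same formulas define the inverse of $\varepsilon$, which we also denote by $\varepsilon$. Set
\[
U_0=X^{\varphi^\vee}T_{s_\varphi},\qquad U_i=T_i^{-1}\quad(1\le i\le r).
\]
Then $\varepsilon$ exchanges $T_j$ and $U_j$. So the $U_j$ generate $H^X$, and satisfy the braid relations and the quadratic relations with parameters $t_j^{-1}$. The Fourier automorphism is $\sigma=\varepsilon\eta$. It satisfies $\sigma(T_j)=U_j^{-1}$ and $\sigma(X^\mu)=Y^{-\mu}$. The group $\Gamma$ is generated by $\sigma$ and $\tau_+$, and it fixes $H_0$ pointwise.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item For dominant $\mu\in Q^\vee$, we have $T_{\tau(w_0\mu)}=T_{w_0}Y^\mu T_{w_0}^{-1}$ and $\sigma(Y^\mu)=T_{w_0}^{-1}X^{w_0\mu}T_{w_0}$.
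\item If $w=\tau(\mu)u$ and $wC$ lies in the dominant chamber (at level $1$), then $U_w=X^\mu T_u$.
\item The automorphism $\kappa=\tau_+^{-1}\sigma\tau_+^{-1}$ fixes $T_0,\dots,T_r$, and $\tau_+^{-1}\sigma\kappa=\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lengths add on both sides of $w_0\tau(\mu)=\tau(w_0\mu)w_0$, which gives the first identity. Applying it to $-w_0\mu$ gives $\eta(Y^\mu)=T_{\tau(-\mu)}^{-1}=T_{w_0}Y^{w_0\mu}T_{w_0}^{-1}$. Now apply $\varepsilon$.

(2) The point $\mu=w\cdot0$ is dominant. The walls separating $wC=\mu+uC$ from $\mu+C$ are the $l(u)$ hyperplanes $\alpha=\alpha(\mu)$ with $\alpha>0$ and $u^{-1}\alpha<0$. For such $\alpha$ we have $0<\alpha<\alpha(\mu)$ on the interior of $wC$. So $\alpha(\mu)\geq1$, and the wall does not separate $C$ from $wC$. Hence $l(\tau(\mu))=l(w)+l(u)$ and $Y^\mu=T_wT_{u^{-1}}$. Now apply $\varepsilon$.

(3) We have $\tau_+^{-1}(T_0)=q^{-1}T_0^{-1}X^{\varphi^\vee}$. Its image under $\sigma$ is $q^{-1}U_0Y^{-\varphi^\vee}=\tau_+(T_0)$, so $\kappa$ fixes $T_0$. Thus $\tau_+^{-1}\sigma\kappa$ sends $T_j$ to $\tau_+^{-1}(U_j^{-1})=U_j^{-1}$. Since it equals $\kappa\sigma\tau_+^{-1}$, it sends $X^\mu$ to $\kappa(Y^{-\mu})=Y^{-\mu}$.
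\end{proof}

\subsection{Standard families}
Let $A_0,\dots,A_r$ be operators satisfying the braid relations and $(A_j-e_j)(A_j+e_j^{-1})=0$.

\begin{definition}
A family of vectors $(f_y)_{y\in E}$ is \emph{standard of level $k$} for the $A_j$ if, for the level $k$ action,
\begin{equation}\label{eq:std}
A_jf_y=\begin{cases}f_{s_jy},&a_j(y)>0,\\ e_jf_y,&a_j(y)=0,\\ f_{s_jy}+(e_j-e_j^{-1})f_y,&a_j(y)<0.\end{cases}
\end{equation}
\end{definition}

Suppose vectors $f_c$ are given for $c\in kC$, with $A_jf_c=e_jf_c$ whenever $a_j(c)=0$. They extend uniquely to a standard family, by $f_y=A_wf_c$ where $w$ is shortest with $wc=y$. This is the usual description of a parabolic module \cite{D}. In a standard family we always have $f_y=A_{u_y}f_{y_+}$.

\section{Representations and Whittaker functions}\label{sec:reps}

In this section, we check that \eqref{eq:rep} defines a representation, and we compute its two standard families. We omit $\pi_{m,n}$ from the notation when there is no ambiguity.

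\subsection{The representation of level $m$}
Expanding \eqref{eq:rep}, we find $T_jx^y=t_jx^y$ when $d=0$. When $d\neq0$ has sign $e=\pm1$, we find
\begin{equation}\label{eq:string}
T_j^{\,e}\,x^y=t_j^{-e\chi(d)}z_j^{-d}x^y-e\,(t_j-t_j^{-1})\sum_pz_j^{-p}x^y,
\end{equation}
where $p$ runs over the integers strictly between $0$ and $d$. The sum is empty when $|d|\le1$. We write $w_0$ also for the operator $x^y\mapsto x^{w_0y}$.

\begin{proposition}\label{prop:rep}
The operators $\pi_{m,n}(T_j)$ and $\pi_{m,n}(X^\mu)$ define a representation of $\HH$. Moreover,
\begin{equation}\label{eq:shift}
\pi_{m+n,n}=\pi_{m,n}\circ\tau_+,\qquad w_0\,\pi'_{m,n}(T_j)=\pi_{-m,n}(T_{j^*})^{-1}\,w_0 .
\end{equation}
\end{proposition}

\begin{proof}
For $m=0$, the substitution $x^y\mapsto x^{y/n}$ gives the representation $\bigoplus_c\pi_{c,q^c}$ of \cite[Theorem 1.1 and Section 1.4]{SSV2}. For general $m$, and any $v\in E$ with $a_j(v)=0$, we have $\pi_{m,n}(T_j)=x^v\pi_{0,n}(T_j)x^{-v}$. Each defining relation of $\HH$ involves at most two of the $T_j$, and the corresponding $a_j$ have a common zero. So the relations follow from the case $m=0$.

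Raising $m$ by $n$ raises $d$ by $1$ for $j=0$. Then \eqref{eq:rep} gives $z_0\pi_{m+n,n}(T_0)=\pi_{m,n}(T_0)-(t_0-t_0^{-1})=\pi_{m,n}(T_0)^{-1}$, which is the first identity. The second follows from \eqref{eq:string}, because $w_0$ replaces $d$ by $-d$ and $z_j'$ by $z_{j^*}^{-1}$.
\end{proof}

\subsection{Whittaker functions of degree $n$}
Call an operator on $\F[E]$ \emph{triangular} if it sends each $x^y$ to a nonzero multiple of $x^y$ plus a combination of the $x^z$ with $z\in Wy+Q^\vee$ and $|z|<|y|$. Since $Wy+Q^\vee$ is discrete, triangular operators form a group. They preserve the spaces $F_\delta=\operatorname{span}\{x^y:|y|\le\delta\}$.

\begin{lemma}\label{lem:JK}
\begin{enumerate}
\item The operators $\sJ_n$, $\sK_n$ and $R_n$ are triangular, with entries in $\K$, and they preserve the span of each class $Wy+nQ^\vee$. The diagonal entry of $R_n$ at $x^y$ is $\prod t_\alpha$, taken over the $\alpha\in\Phi^+$ with $\alpha(y)\in n\Z\setminus\{0\}$.
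\item If $|\alpha(y)|<n$ for all $\alpha$, then $J^n_y=K^n_y=x^y$. In particular, $R_n$ is the identity on $F_\delta$ when $n>\sqrt2\,\delta$.
\item We have $J^n_y=\nu_0(y_+)\,T_{u_y}T_{w_0}^{-1}x^{y_-}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:string} along reduced words for $u_y$ and $v_y$. The terms of the sum in \eqref{eq:string} lie strictly inside the segment $[y,s_iy]$, so they have smaller norm, and no $T_i$ increases norms. The diagonal entry of $\sJ_n$ is the product of the $t_\alpha$ with $\alpha>0$ and $\alpha(y)\in n\Z_{>0}$. That of $\sK_n$ is the product of the $t_\alpha^{-1}$ with $\alpha>0$ and $\alpha(y)\in n\Z_{<0}$. This proves (1) and (2).

For (3), we have $T_{u_y}T_{w_0}^{-1}=T_{w_0u_y^{-1}}^{-1}$. The element $w_0u_y^{-1}$ is the longest one sending $y$ to $y_-$. So it equals $w'v_y$, with lengths adding, where $w'$ is the longest element fixing $y_-$. Finally, $T_{w'}x^{y_-}=\nu_0(y_+)x^{y_-}$.
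\end{proof}

\begin{lemma}\label{lem:L}
The elements $L_y=\nu_0(y_+)^{-1}\pi_n(U_{u_y})x^{y_+}$ form a basis of $\F[E]$. They are a standard family of level $n$ for $U_0,\dots,U_r$.
\end{lemma}

\begin{proof}
The $L_z$ and the $K^n_z$, for $z\in Wy$, both span $H_0x^{y_+}$. So the $L_y$ form a basis by Lemma \ref{lem:JK}.

Let $c\in nC$ and $u\in W$. As $T_u$ is applied to $x^c$ letter by letter, $d$ takes the values $\alpha(c)/n\in[0,1]$ for the $\alpha\in\Phi^+$ with $u\alpha<0$. Hence
\begin{equation}\label{eq:Tu}
T_ux^c=\prod_{\substack{\alpha>0,\ u\alpha<0\\ \alpha(c)=0}}t_\alpha\prod_{\substack{\alpha>0,\ u\alpha<0\\ \alpha(c)=n}}t_\alpha^{-1}\cdot x^{uc}.
\end{equation}
If $\alpha_i(c)=0$, then $U_ix^c=t_i^{-1}x^c$. Suppose $\varphi(c)=n$. The positive roots made negative by $s_\varphi$ are $\varphi$ and some pairs $\{\alpha,\varphi-\alpha\}$ of equal length. The contribution of each pair to \eqref{eq:Tu} is $1$, so $U_0x^c=t_0^{-1}x^{n\varphi^\vee+s_\varphi c}=t_0^{-1}x^c$. Thus the $L_c$ extend to a standard family of level $n$. It suffices to show that this family agrees with $L_y$ for dominant $y$.

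Write such a $y$ as $wc$ at level $n$, with $w=\tau(\mu)u$ shortest. Then $w$ maps the positive affine roots vanishing at $c$ bijectively onto those vanishing at $y$. It follows that every $\alpha\in\Phi^+$ is nonnegative on $w(nC)$, so $U_w=X^\mu T_u$ by Lemma \ref{lem:alg}(2). The positive affine roots vanishing at $c$ are the $\alpha\in\Phi^+$ with $\alpha(c)=0$, and the $n-\alpha$ with $\alpha\in\Phi^+$ and $\alpha(c)=n$. Among those vanishing at $y$, the ones with positive gradient are the $\alpha\in\Phi^+$ with $\alpha(y)=0$. Therefore
\[
\nu_0(y)=\prod_{\substack{\alpha>0,\ u\alpha>0\\ \alpha(c)=0}}t_\alpha\prod_{\substack{\alpha>0,\ u\alpha<0\\ \alpha(c)=n}}t_\alpha .
\]
The scalar in \eqref{eq:Tu} is then $\nu_0(c)/\nu_0(y)$, and $U_wL_c=\nu_0(y)^{-1}x^{n\mu+uc}=L_y$.
\end{proof}

\subsection{Whittaker functions of the loop group}
Let $m\geq1$, let $\widetilde W$ act at level $m$, and put $\xi^y=q^{-|y|^2/2mn}x^y$. Since $|s_0y|^2=|y|^2+2m\,a_0(y)$, we have
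\[
z_j^{-a_j(y)/n}\,\xi^y=\xi^{s_jy}\qquad(0\le j\le r).
\]
By definition, $I_y=I^{m,n}_y$ is the standard family of level $m$ for $T_0,\dots,T_r$ with $I_c=\xi^c$ for $c\in mC$.

\begin{lemma}\label{lem:I}
Suppose $b(y)\geq-n$ for every positive affine root $b$ of level $m$. Then
\[
I_y=\prod_{b>0,\ b(y)=-n}t_b^{-1}\cdot\xi^y .
\]
In particular, $I_y=\nu_{m+n}(y)^{-1}\xi^y$ for $y\in(m+n)C$.
\end{lemma}

\begin{proof}
We induct on the number of positive $b$ with $b(y)<0$. If there are none, then $y\in mC$. Otherwise choose $j$ with $a_j(y)<0$. The reflection $s_j$ permutes the positive affine roots other than $a_j$, so the induction hypothesis applies to $s_jy$. Here $d=a_j(s_jy)/n$ lies in $(0,1]$, and \eqref{eq:string} gives $T_j\xi^{s_jy}=t_j^{-\chi(d)}\xi^y$. Since $I_y=T_jI_{s_jy}$, the formula follows.

For $y\in(m+n)C$ the hypothesis holds, with equality exactly when $b=m-\alpha$ and $\alpha(y)=m+n$.
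\end{proof}

\section{Metaplectic reciprocity}\label{sec:recip}

We first prove a form of the reciprocity law that inverts the parameters and is symmetric in $m$ and $n$. Fix $m,n\geq1$. Let $L_y$ and $I_y$ be the two standard families of $\pi_{m,n}$, and let $L'_y$ and $I'_y$ be those of $\pi'_{n,m}$. Then $L$ and $I'$ have level $n$ and parameters $t_j^{-1}$, while $I$ and $L'$ have level $m$ and parameters $t_j$.

\begin{theorem}\label{thm:Psi}
The linear map $\Psi$ defined by $\Psi L_y=I'_y$ is invertible, and
\[
\Psi I_y=L'_y,\qquad \Psi\,\pi_{m,n}(h)=\pi'_{n,m}(\varepsilon h)\,\Psi\qquad(y\in E,\ h\in\HH).
\]
\end{theorem}

\begin{proof}
The map is well defined by Lemma \ref{lem:L}. By \eqref{eq:std}, it intertwines $U_j$ with $T_j=\varepsilon(U_j)$. So the intertwining relation holds for all $h\in H^X$, and it remains to prove it for $h=T_0$.

For $y\in(m+n)C$, Lemmas \ref{lem:L} and \ref{lem:I} give
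\[
I_y=\beta(y)L_y,\qquad \beta(y)=q^{-|y|^2/2mn}\,\nu_0(y)\,\nu_{m+n}(y)^{-1}.
\]
The scalar $\beta(y)$ is symmetric in $m$ and $n$, and is inverted when the parameters are inverted. Hence $I'_y=\beta(y)^{-1}L'_y$, and so $\Psi I_y=L'_y$. Since $\Psi$ intertwines the actions of $H_0$, this extends to the Weyl group orbit of $(m+n)C$:
\begin{equation}\label{eq:D}
\Psi I_y=L'_y\qquad\text{whenever }|\alpha(y)|\le m+n\text{ for all }\alpha .
\end{equation}

Now put $y_0=\frac m2\varphi^\vee$, a point of $mC$ with $a_0(y_0)=0$, and consider
\[
P=\{y\in E:|\alpha(y-y_0)|\le n\text{ for all }\alpha\}=y_0+W(nC).
\]
This set is stable under $s_0$ acting at level $m$, and \eqref{eq:D} holds on it. For $y\in P$, the vector $T_0I_y$ is a combination of $I_y$ and $I_{s_0y}$ given by \eqref{eq:std}, and $U_0L'_y$ is the same combination of $L'_y$ and $L'_{s_0y}$. So $I_y$ belongs to
\[
M=\{f\in\F[E]:\Psi\,\pi_{m,n}(T_0)f=\pi'_{n,m}(\varepsilon T_0)\,\Psi f\}.
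\]
For $y\in P$ and any positive affine root $b$ of level $m$, we have $b(y)\geq b(y_0)-n\geq-n$. By Lemma \ref{lem:I}, $I_y$ is a nonzero multiple of $x^y$. Thus $x^y\in M$ for all $y\in P$.

Since $\Psi$ intertwines the actions of the $X^\mu$, relation \eqref{eq:cross} shows that $M$ is stable under them. As $P+nQ^\vee=E$, we conclude that $M=\F[E]$. This proves the intertwining relation.

Now $\Psi I_y$ and $L'_y$ are standard families of level $m$ for the same operators, and they agree on $mC$ by \eqref{eq:D}. So they agree everywhere. With the roles of the two representations reversed, the same argument gives a map sending $L'_y$ to $I_y$ and $I'_y$ to $L_y$. This is the inverse of $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recip}]
The $I_y$ form a basis by Theorem \ref{thm:Psi}. Let $D=\pi_m(T_{w_0})^{-1}w_0$. We claim that
\[
D\,\pi'_{n,m}(\varepsilon h)=\pi_{-n,m}(\sigma h)\,D\qquad(h\in\HH).
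\]
For $h=T_i$ with $i\geq1$, this follows from \eqref{eq:shift} and $T_{w_0}^{-1}T_{i^*}=T_iT_{w_0}^{-1}$. Let $\mu$ be dominant. For $h=Y^\mu$, the claim is the second identity of Lemma \ref{lem:alg}(1). For $h=X^\mu$, \eqref{eq:shift} gives $w_0\,\pi'_{n,m}(Y^\mu)=\pi_{-n,m}(T_{\tau(w_0\mu)})^{-1}w_0$, and the claim follows from the first identity of Lemma \ref{lem:alg}(1). These elements and their inverses generate $\HH$.

So $D\Psi$ has the required intertwining property. Finally,
\[
D\Psi I_y=DL'_y=\nu_0(y_+)\,\pi_m(T_{u_y}T_{w_0}^{-1})x^{y_-}=J^m_y
\]
by Lemma \ref{lem:JK}(3). Hence $\cS_{m,n}=D\Psi$.
\end{proof}

\section{Factorization over the rationals}\label{sec:fact}

In this section, we express the operators $\cS_{m,n}$ through the matrices $R_k$. Suppose $|\alpha(y)|<m+n$ for all $\alpha$. Then $I^{m,n}_y=q^{-|y|^2/2mn}K^n_y$ by Lemma \ref{lem:I}, and so
\begin{equation}\label{eq:small}
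\cS_{m,n}K^n_y=q^{|y|^2/2mn}J^m_y .
\end{equation}
The following relation reduces everything to this case.

\begin{proposition}\label{prop:five}
For $m,n\geq1$, we have $\cS_{m,n}=\cS_{m,m+n}\,\cS_{m+n,n}$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:recip} and \eqref{eq:shift},
\begin{align}
\cS_{m+n,n}\,\pi_{m,n}(h)&=\pi_{m,m+n}(\kappa h)\,\cS_{m+n,n},\label{eq:kappa}\\
\cS_{m,m+n}\,\pi_{m,m+n}(h)&=\pi_{-n,m}(\tau_+^{-1}\sigma h)\,\cS_{m,m+n}.\notag
\end{align}
By Lemma \ref{lem:alg}(3), both sides of the asserted identity therefore intertwine $\pi_{m,n}$ with $\pi_{-n,m}\circ\sigma$. By Lemma \ref{lem:L}, it is enough to compare them on $x^c$ for $c\in nC$. Here $K^k_c=x^c$ for every $k$, and $J^{m+n}_c=x^c$ by Lemma \ref{lem:JK}(2). Since
\[
\frac1{mn}=\frac1{m(m+n)}+\frac1{(m+n)n},
\]
formula \eqref{eq:small} shows that both sides send $x^c$ to $q^{|c|^2/2mn}J^m_c$.
\end{proof}

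Let $0=\theta_0<\theta_1<\dots<\theta_k=1$ be the Farey sequence of order $N$, with $\theta_j=p_j/n_j$ in lowest terms. Recall that
\begin{equation}\label{eq:farey}
p_jn_{j-1}-p_{j-1}n_j=1,\qquad n_{j-1}+n_j>N,
\end{equation}
and that the sequence of order $N+1$ is obtained by inserting some of the mediants $(p_{j-1}+p_j)/(n_{j-1}+n_j)$.

\begin{theorem}\label{thm:fact}
Let $\theta=\theta_i>0$ have denominator $n=n_i$. Then, on $\F[E]$,
\[
\cS_{n_0,n_1}\cS_{n_1,n_2}\cdots\cS_{n_{i-1},n_i}=\sB_\theta G^\theta\sJ_n^{-1}=\Xi_\theta .
\]
In particular, $\cS_{1,1}=\sB_1G\sJ_1^{-1}$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:five}, the left side does not change when $N$ increases. Fix $\delta$ and take $N>\sqrt2\,\delta$. By \eqref{eq:small} and \eqref{eq:farey},
\[
\cS_{n_{j-1},n_j}=\sJ_{n_{j-1}}G^{\theta_j-\theta_{j-1}}\sK_{n_j}^{-1}\quad\text{on }F_\delta ,
\]
and this operator preserves $F_\delta$. Using $\sK_{n_j}^{-1}=R_{n_j}\sJ_{n_j}^{-1}$, the product becomes
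\[
\sJ_1R(\theta_1)\cdots R(\theta_i)\,G^{\theta}\sJ_n^{-1}.
\]
The remaining factors of $\sB_\theta$ have denominators greater than $N$, so they are the identity on $F_\delta$ by Lemma \ref{lem:JK}(2).
\end{proof}

\begin{remark}
The same insertions can be made starting from any pair $(m,n)$. Since $I^{m,n}_y=\cS_{m,n}^{-1}J^m_y$, this expresses the Whittaker functions of the loop group through the finite-type Whittaker functions of degrees $am+bn$, for coprime $a,b\geq0$.
\end{remark}

We recall the facts about Macdonald polynomials that we need \cite{Ch,Ma}. The $E_\lambda$, for $\lambda\in\Lambda$, are joint eigenfunctions of the $\pi(Y^\mu)$, and the joint spectrum is simple. They are unitriangular in the monomials, for a partial order in which $\mu<\lambda$ implies $|\mu|\le|\lambda|$. For $c\in C\cap\Lambda$, we have $E_c=x^c$. The coefficients of $E_\lambda$ have finite limits at $q=0$ and $q=\infty$, and the limit of $E_\lambda$ at $q=\infty$ is a multiple of $J^1_\lambda$; see \cite{I2} and \cite[Theorem 6.49]{SSV2}.

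\begin{proof}[Proof of Theorem \ref{thm:wall}(1)]
Identity \eqref{eq:kappa} also holds for $m=0$. Since $\kappa$ fixes the $Y^\mu$, the operator $\cS_{1,1}$ commutes with the $\pi(Y^\mu)$, and $E_\lambda$ is an eigenfunction of it. By Theorem \ref{thm:fact}, $\cS_{1,1}$ is triangular, so the eigenvalue is its diagonal entry at $x^\lambda$. For an integer $a\ne0$, exactly $|a|$ rational numbers in $(0,1]$ have denominator dividing $a$. So by Lemma \ref{lem:JK}(1) the diagonal entry is $q^{|\lambda|^2/2}\prod_{\alpha>0}t_\alpha^{|\alpha(\lambda)|}$. Thus $\nabla=\cS_{1,1}$ on $\F[\Lambda]$, and Theorem \ref{thm:fact} gives the formula.
\end{proof}

\section{Iwahori--metaplectic duality at the $q$-level}\label{sec:duality}

We now prove Theorem \ref{thm:duality}. The Whittaker limit, and also the stable bases of the next section, are controlled by the following estimate.

\begin{lemma}\label{lem:est}
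Let $\theta>0$ be real, let $\lambda\in\Lambda$, and put $f=q^{\theta|\lambda|^2/2}G^{-\theta}\sB_\theta^{-1}E_\lambda$. As $q\to\infty$, the polynomial $f$ tends to a nonzero multiple of $x^\lambda$. If $\theta$ is irrational, then $f$ also has a finite limit as $q\to0$.
\end{lemma}

\begin{proof}
Put $\delta=|\lambda|$ and work in the finite-dimensional space $F_\delta\cap\F[\Lambda]$. Let $\mathrm{pr}$ be the projection onto the monomials of norm exactly $\delta$. The operator $\sB_\theta$ is triangular with diagonal entries in $\K^\times$. So $\mathrm{pr}f$ is obtained from $\mathrm{pr}E_\lambda$ by rescaling monomials by elements of $\K^\times$. Hence $\mathrm{pr}f$ has a finite limit at $q=0$, and tends to a nonzero multiple of $x^\lambda$ at $q=\infty$.

Since $R(\zeta+1)=GR(\zeta)G^{-1}$, Theorem \ref{thm:wall}(1) gives $\nabla\sB_\theta=\sB_{\theta+1}G$. So $f$ is an eigenvector of
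\[
Z=G^{-\theta}\sB_\theta^{-1}\nabla\sB_\theta G^\theta=G^{-\theta}\Big(\prod_{\theta<\zeta\le\theta+1}R(\zeta)\Big)G^{\theta+1},
\]
with eigenvalue $\omega\in q^{\delta^2/2}\K^\times$. Dropping trivial factors, we can write
\[
Z=G^{e_0}R_{k_1}G^{e_1}\cdots R_{k_p}G^{e_p},\qquad e_0>0,\quad e_j\geq0,\quad \sum e_j=1 .
\]
As $q\to\infty$, the operator $q^{-e\delta^2/2}G^e$ tends to $\mathrm{pr}$ for $e>0$. The $R_k$ do not involve $q$. Hence $A=(1-\mathrm{pr})\,\omega^{-1}Z$ tends to $0$. Now $f-\mathrm{pr}f=Af$, so $f=(1-A)^{-1}\mathrm{pr}f$ has the same limit as $\mathrm{pr}f$.

If $\theta$ is irrational, then $e_p>0$. As $q\to0$, the operator $q^{e\delta^2/2}G^{-e}$ tends to $\mathrm{pr}$ for $e>0$. So the same argument applies to $\omega Z^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
(1) By \eqref{eq:shift}, we may replace $m$ by its remainder modulo $n$. If this is nonzero, Theorem \ref{thm:recip} lets us replace $(m,n)$ by $(-n,m)$, which has smaller degree. The process ends at $(0,k)$, where $k=\gcd(m,n)$. Each step preserves $\F[\Lambda]$, because $I^{m,n}_y$ and $J^m_y$ are supported on $Wy+Q^\vee$. So for $k=1$ we obtain a twist of $\pi$.

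For the converse, note that $\F[\Lambda]$ is generated under $\pi$ by the $E_c=x^c$ with $c\in C\cap\Lambda$, one for each coset of $Q^\vee$. An endomorphism acts on each $E_c$ by a scalar, so the endomorphism algebra of $\pi$, or of any twist of it, has dimension $|\Lambda/Q^\vee|$. On the other hand, $\pi_{m,n}$ preserves the span of each class $W\lambda+kQ^\vee$. For $k>1$ there are more than $|\Lambda/Q^\vee|$ such classes in $\Lambda$.

(2) Write $\theta=\theta_i$ in a Farey sequence. By \eqref{eq:farey}, we have $m\equiv n_{i-1}\bmod n$, and $-n_{j+1}\equiv n_{j-1}\bmod n_j$ for $0<j<i$. So by Theorem \ref{thm:recip} and \eqref{eq:shift}, the operator $\cS_{n_j,n_{j+1}}$ intertwines $\pi_{n_j,n_{j+1}}$ with a pullback of $\pi_{n_{j-1},n_j}$ by an element of $\Gamma$. For $j=0$ the same holds with $\pi_{0,1}$ as the target. Composing these maps and using Theorem \ref{thm:fact} gives the assertion.

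(3) We have $\mathcal{E}_\lambda=\sJ_nf$, with $f$ as in Lemma \ref{lem:est}. Since $\sJ_n$ does not involve $q$, the first statement follows. For antidominant $\lambda$ we have $J^n_\lambda=x^\lambda$. The operator $\Xi_\theta$ intertwines the actions of $\mathbf{1}^-$, because $\gamma$ fixes $H_0$. This gives the second statement.
\end{proof}

\begin{example}
In type $A_1$, write $x^k$ and $E_k$ for $x^y$ and $E_y$ with $\alpha(y)=k$. Then
\[
E_2=x^2+\frac{q(t^2-1)}{qt^2-1},\qquad J^1_2=tx^2+t-t^{-1},\qquad J^2_2=tx^2 .
\]
For $(m,n)=(1,2)$ we have $\theta=1/2$, and
\[
t\,\mathcal{E}_2=x^2+\frac{q^{1/2}(t-t^{-1})}{qt^2-1}.
\]
The constant term vanishes as $q\to\infty$, leaving a multiple of $J^2_2$. The two exponents lie in different orbits of $W\ltimes2Q^\vee$, which cannot happen for the level zero eigenfunctions of \cite{SSV2}.
\end{example}

\section{Stable bases and Weyl characters}\label{sec:stable}

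In this section, we characterize the bases $\sB_\theta x^\lambda$, and then specialize the factorization of $\nabla$ to antisymmetric polynomials.

\begin{proof}[Proof of Theorem \ref{thm:wall}(2)]
If $\mu\in W\lambda+nQ^\vee$, then $(|\mu|^2-|\lambda|^2)/2\in n\Z$. So by Lemma \ref{lem:JK}(1), the operators $R(\zeta)^{\pm1}$ and $\sB_\theta^{\pm1}$ on $\F[\Lambda]$ have entries in $\K[q^{\pm1}]$.

Let $\mathcal{O}\subset\F$ be the ring of elements with finite limits at both $q=0$ and $q=\infty$. Define $\mathsf{E}x^\mu=E_\mu$ and $M=G^{-\theta}\sB_\theta^{-1}\mathsf{E}G^\theta$. By Lemma \ref{lem:est}, $M$ has entries in $\mathcal{O}$. Its matrix is upper triangular for a suitable ordering of the monomials, with diagonal entries in $\K^\times$. So $M^{-1}$ has entries in $\mathcal{O}$ as well.

Write $b=\sum_\mu g_\mu\sB_\theta x^\mu=\sum_\mu c_\mu E_\mu$. The coefficient vectors satisfy $G^{-\theta}g=MG^{-\theta}c$. Therefore (iii) holds if and only if
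\[
q^{\theta(|\lambda|^2-|\mu|^2)/2}g_\mu\in\mathcal{O}\qquad\text{for all }\mu .
\]
Also, (i) holds if and only if all $g_\mu$ lie in $\K[q^{\pm1}]$. It follows that $\sB_\theta x^\lambda$ satisfies (i)--(iii).

Conversely, suppose $b$ does. If $g$ is a nonzero Laurent polynomial in $q$ and $q^eg\in\mathcal{O}$, then $q^eg$ is constant, so $e\in\Z$. Since $\theta$ is irrational and $|\lambda|^2-|\mu|^2$ is rational, we get $g_\mu=0$ unless $|\mu|=|\lambda|$. Now (ii) gives $b\in\K^\times\sB_\theta x^\lambda$.
\end{proof}

Take $\Lambda=P^\vee$, and let $\rho$ be half the sum of the positive coroots. For dominant $\lambda$, let $\mathrm{ch}_\lambda$ be the Weyl character for $\Phi^\vee$. Let $P_\lambda$ be the symmetric Macdonald polynomial with parameters $(q_\alpha,\,q_\alpha t_\alpha^2)$, where $q_\alpha=q^{|\alpha^\vee|^2/2}$. (In this notation, the $E_\lambda$ have parameters $(q_\alpha,t_\alpha^2)$.) We will use the identities
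\begin{equation}\label{eq:CS}
\cW^1_{w(\lambda+\rho)}=(-1)^{l(w)}\,\cW^1_\rho\,\mathrm{ch}_\lambda,\qquad \pi(\mathbf{1}^-)E_{\lambda+\rho}\in\F^\times\,\cW^1_\rho\,P_\lambda .
\end{equation}
These are the Casselman--Shalika formula and the Weyl character formula for Macdonald polynomials \cite[Sections 5.5--5.8]{Ma}.

\begin{corollary}\label{cor:weyl}
There is a unique matrix $A_n$, indexed by dominant coweights, with
\[
(-1)^{l(w_0)}t(w_0)\,\cW^n_{w_0(\lambda+\rho)}=\sum_\mu A_n(\mu,\lambda)\,\cW^n_{\mu+\rho}.
\]
Let $g$ be the diagonal matrix with entries $q^{|\mu+\rho|^2/2}$, and let $n(\zeta)$ be the denominator of $\zeta$. The coefficients of $P_\lambda=\sum_\mu c_\mu\mathrm{ch}_\mu$ form the unique eigenvector of
\[
\Big(\prod_{0<\zeta\le1}g^\zeta A_{n(\zeta)}g^{-\zeta}\Big)\,g
\]
such that $c_\lambda=1$, and $c_\mu=0$ for all other $\mu$ with $|\mu+\rho|\geq|\lambda+\rho|$.
\end{corollary}

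\begin{proof}
Let $\pi_\infty$ be the action of $H_0$ on $\F[\Lambda]$ in which the monomials satisfy \eqref{eq:std} for $1\le j\le r$. The $K^n_y$ satisfy the same relations under $\pi_n$, and so do the $J^n_y$ by Theorem \ref{thm:recip}. Thus $\sJ_n$ and $\sK_n$ intertwine $\pi_\infty$ with $\pi_n$, and $R_n$ commutes with $\pi_\infty$. So does $G$.

The image of $\pi_\infty(\mathbf{1}^-)$ has the basis $|\lambda\rangle=\pi_\infty(\mathbf{1}^-)x^{\lambda+\rho}$, for $\lambda$ dominant. Since $\mathbf{1}^-T_i=-t_i^{-1}\mathbf{1}^-$, we have
\[
\sK_n|\lambda\rangle=\cW^n_{\lambda+\rho},\qquad \sJ_n|\lambda\rangle=(-1)^{l(w_0)}t(w_0)\,\cW^n_{w_0(\lambda+\rho)}.
\]
So $A_n$ is the matrix of $R_n$ in this basis, and $g$ is that of $G$. By \eqref{eq:CS}, $\sJ_1|\lambda\rangle=t(w_0)\cW^1_\rho\,\mathrm{ch}_\lambda$, and $\cW^1_\rho P_\lambda$ is an eigenfunction of $\nabla=\cS_{1,1}$, which commutes with $H_0$. Now apply Theorem \ref{thm:wall}(1). Uniqueness holds because the matrix is triangular, and diagonal entries of different norms involve different powers of $q$.
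\end{proof}

\begin{remark}
Suppose all $t_\alpha$ equal $t$. Applying $\mathbf{1}^-$ to \eqref{eq:string} shows that the $\cW^n_{\lambda+\rho}$ obey the straightening relations of the Fock space of \cite[Section 1.1]{LRS}, with their $t^{1/2}$ equal to our $t^{-1}$. Hence $A_n$ is the matrix of their bar involution, with column $\lambda$ multiplied by $t^{N_\lambda}$, where $N_\lambda$ counts the $\alpha\in\Phi^+$ with $\alpha(\lambda+\rho)\in n\Z$. In type $A$ this is the Leclerc--Thibon involution, as in \cite{GN}.
\end{remark}

\begin{example}
In type $A_1$, on the span of $\mathrm{ch}_2$ and $\mathrm{ch}_0$, only $\zeta=\frac13,\frac12,\frac23,1$ contribute. The product has diagonal entries $q^{9/4}t^3$ and $q^{1/4}t$, and off-diagonal entry $q^{5/4}t^2(t-t^{-1})$. The latter comes from the double cover alone. The eigenvector is
\[
\mathrm{ch}_2+\frac{q-qt^2}{1-q^2t^2}\,\mathrm{ch}_0,
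\]
which is the Macdonald polynomial $P_2$ with parameters $(q,qt^2)$.
\end{example}

\begin{remark}
The operator $\cS_{1,1}$ commutes with the $\pi_{0,1}(T_j)$ on all of $\F[E]$. So the level zero quasi-polynomials $E_y$ and $E_y^\pm$ of \cite{SSV2}, with torus parameter $q^c$, are also eigenfunctions of the product in Theorem \ref{thm:fact}. This gives a triangular linear system for the expansion of $E^\pm_y$ in its $q\to\infty$ limits, whose partially symmetric counterparts are computed in \cite{V}. We do not know whether the resulting partially symmetric polynomials belong to a previously studied family.
\end{remark}

\end{document}
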